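\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Fb{{\mathbf F}}
\newcommand\Cc{{\mathcal C}}
\newcommand\Fc{{\mathcal F}}
\newcommand\Ic{{\mathcal I}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Nc{{\mathcal N}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Qc{{\mathcal Q}}
\newcommand\eps{\epsilon}
\newcommand\id{\operatorname{id}}
\newcommand\ran{\operatorname{ran}}
\newcommand\ess{{\mathrm e}}
\newcommand\cb{{\mathrm{cb}}}

\begin{document}

\title[Akemann--Ostrand subalgebras]{Akemann--Ostrand subalgebras of biexact von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every biexact von Neumann algebra with separable predual, a weakly dense exact
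C$^*$--subalgebra $A$ is constructed, together with a nuclear C$^*$--algebra that contains $A$ and
commutes with $JAJ$ modulo the compact operators. It follows that biexactness, condition
(AO)$^+$ and the strong condition (AO) are equivalent. In particular, the last two pass to
subalgebras with expectation. The proof alters a generating sequence on a
summable family of small corners, in which finite dimensional representations are placed.
\end{abstract}
\maketitle

\section{Introduction}

The biexact von Neumann algebras of Ding and Peterson~\cite{DP} form a class that contains the
amenable algebras, the free group factors and the free Araki--Woods factors. Let $M$ be a biexact
von Neumann algebra with separable predual, in standard form on a Hilbert space $H$ with
conjugation $J$. We will construct separable unital C$^*$--algebras $A\subseteq M$ and
$\Cc\subseteq B(H)$ with the following properties:
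\begin{enumerate}
\item[(I)] $A$ is exact and weakly dense in $M$;
\item[(II)] there is a unital completely positive map $\theta:A\otimes JAJ\to B(H)$ such that
$\theta(a\otimes JbJ)-aJbJ$ is compact for all $a,b\in A$;
\item[(III)] $\Cc$ is nuclear and contains $A$, and $[c,JaJ]$ is compact for all $c\in\Cc$ and $a\in A$.
\end{enumerate}

Properties of this kind go back to the work of Akemann and Ostrand~\cite{AO} on free groups.
Ozawa~\cite{Oz04} isolated \emph{condition} (AO) and deduced solidity from it. The condition asks
for weakly dense unital C$^*$--subalgebras of $M$ and $M'$, the first locally reflexive, whose
product map into the Calkin algebra is continuous for the spatial tensor norm. Two stronger forms
have since come into use. Isono's \emph{condition} (AO)$^+$ \cite[\S3.1]{Is} asks that (II) hold
for some weakly dense, locally reflexive, unital $A$. It was introduced to prove strong solidity
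and absence of Cartan subalgebras. The \emph{strong condition} (AO) of Houdayer and Isono
\cite[Definition 2.6]{HI} asks for unital $A$ and $\Cc$ satisfying (I) and (III). It is the basis
of their unique prime factorization theorem for type III factors.

All three conditions depend on finding a good dense C$^*$--algebra. In the standard examples one
is supplied by a group, a quantum group or a Fock space. An arbitrary subfactor of $L(\Fb_2)$
comes with no such algebra. Biexactness, whose definition is recalled in~\S2, involves no choice
of generators, and it passes to subalgebras with expectation. Ding and Peterson proved that each
of (AO)$^+$ and strong (AO) implies biexactness. To our knowledge the converse has remained open,
even with the conclusion weakened to (AO), and even for subfactors of free group factors.
Our main result is that it holds.

\begin{thm}\label{thm:main}
For a von Neumann algebra $M$ with separable predual, the following are equivalent:
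\begin{enumerate}
\item $M$ is biexact;
\item $M$ satisfies condition {\rm(AO)}$^+$;
\item $M$ satisfies the strong condition {\rm(AO)};
\item there are separable unital C$^*$--algebras $A$ and $\Cc$ satisfying {\rm(I)}, {\rm(II)} and {\rm(III)}.
\end{enumerate}
\end{thm}

Since exact algebras are locally reflexive, (4) implies (2) and (3), and these imply (1) by
\cite{DP}. What we prove is that (1) implies (4). As a consequence, every von Neumann subalgebra
of a free group factor satisfies the strong condition (AO) in its own standard form.

The construction adapts the one by which Brown and Dykema~\cite{BD} found weakly dense Popa
algebras in free group factors, which in turn builds on \cite{Da} and~\cite{Br}. Their
connecting maps have the form
\[
x\mapsto(1-p)\sigma(x)(1-p)\oplus\pi(x),
\]
where $\pi$ is a finite dimensional representation living under a small projection $p$. The finite
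dimensional corners determine the norm of the limit algebra. Their traces are summable, so they
leave its weak closure unchanged. We work inside $M$, and repeatedly replace a tuple $y$ of
generators by
\[
h^{1/2}yh^{1/2}\oplus\rho .
\]
Here $h$ is an almost central positive contraction, strongly close to $1$, which removes the part
of $M$ where the approximations given by biexactness fail in norm. The tuple of matrices $\rho$
lives in the kernel of $h$. The cutoff gives upper bounds for essential norms, and the corner
gives matching lower bounds for spatial tensor norms. The corners also make the limit algebra
exact and homotopy equivalent to $\Cpx$. The homotopy trivializes the extension in (II),
and this produces $\Cc$.

Some other ideas are borrowed as well. The residual finite dimensionality used in~\cite{BD} is
replaced by Voiculescu's argument for the quasidiagonality of cones~\cite{Vo91}. The passage from
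weak approximation to norm approximation on a large corner is a noncommutative Egorov theorem, as
in \cite[\S3]{DP}. A recursion with summable strong errors appears in Ozawa's study of weak
exactness~\cite{Oz07}, where it yields an operator system.

Here is the plan. In~\S2 we turn biexactness into norm estimates on large corners. In~\S3 we carry
out one step of the construction. In~\S4 we iterate, and obtain (I) and (II) for factors that are
not of type I. Property (III) for these factors is proved in~\S5. In~\S6 we treat the
general case and draw some consequences.

The symbol $\otimes$ means the spatial C$^*$--tensor product, and u.c.p.\ abbreviates
unital completely positive. We write $\Qc$ for the Calkin algebra of $H$, $\dot T$ for the image of
$T$ in $\Qc$, and $\|T\|_\ess=\|\dot T\|$. For $x\in M$ we put $x'=JxJ$. We fix a cyclic and separating unit vector
$\xi_0$ with $J\xi_0=\xi_0$, and $\omega$ is its vector state. Thus a bounded sequence of positive
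elements $x_n\in M$ tends strongly to $0$ if and only if $\omega(x_n)\to0$.

\section{Biexactness on Large Corners}

The goal of this section is Proposition~\ref{prop:local}, which is the only form of
biexactness that the construction needs. We begin with the definition.

Magajna's $M$--topology~\cite{Ma} on $B(H)$ is given by the seminorms
\[
s_\chi(T)=\inf\{\chi(c^*c)^{1/2}\,\|Z\|\,\chi(d^*d)^{1/2}: T=c^*Zd,\ c,d\in M,\ Z\in B(H)\},
\]
where $\chi$ is a normal positive functional on $M$. The $M'$--topology is defined in the same way.
Following \cite{DKP} and~\cite{DP}, let $\mathbb K^{\infty,1}(M)$ be the closure of $K(H)$ with
respect to both topologies, and let $\mathbb S(M)$ consist of those $T\in B(H)$ with
$[T,M']\subseteq\mathbb K^{\infty,1}(M)$. Then $M$ is \emph{biexact} if there are nets of u.c.p.\ maps
$\phi_i:M\to M_{k(i)}$ and $\psi_i:M_{k(i)}\to\mathbb S(M)$ such that
\begin{equation}\label{eq:B1}
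s_\chi(\psi_i\phi_i(x)-x)\to0\qquad(x\in M,\ \chi\in M_*^+).
\end{equation}

Call a state $f$ on $B(H)$ a \emph{binormal state at infinity} if it vanishes on $K(H)$ and its
restrictions to $M$ and $M'$ are normal. Let $\Nc$ be the intersection of the kernels of all such
states. It is a self--adjoint subspace of $B(H)$. For such a state, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|f(T)|\le s_{f|_M}(T),
\end{equation}
and likewise for $M'$. So $f$ is continuous for both topologies, and
$\mathbb K^{\infty,1}(M)\subseteq\Nc$. In particular,
\begin{equation}\label{eq:B2}
[\psi_i(m),b']\in\Nc\qquad(m\in M_{k(i)},\ b\in M).
\end{equation}
Biexactness will be used only through \eqref{eq:B1} and~\eqref{eq:B2}.

\begin{lem}\label{lem:egorov}
Given a finite subset of $\Nc$ and $\eps,\eta>0$, there is a projection $p\in M$ such that
$\omega(1-p)<\eta$ and $\|pp'Tpp'\|_\ess\le\eps$ for all $T$ in the subset.
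\end{lem}
\begin{proof}
We may assume that the subset consists of self--adjoint operators and is closed under $T\mapsto-T$.
Fix $T$ in it and $\delta>0$. We claim that there are $a,b\in M_+$ with $\omega(a+b)\le\delta$ and
\begin{equation}\label{eq:dom}
T\le\eps/3+a+b'\quad\text{in }\Qc .
\end{equation}
If not, the convex set formed by the images of the operators $\eps/3+a+b'-T$ misses the open convex cone of
positive invertible elements of $\Qc$. By the Hahn--Banach theorem, there is then a state $f$ on $B(H)$,
vanishing on $K(H)$, such that
\[
\eps/3+f(a)+f(b')\le f(T)
\]
whenever $a,b\in M_+$ and $\omega(a+b)\le\delta$. By scaling,
$f(a)\le\delta^{-1}\|T\|\omega(a)$ and $f(b')\le\delta^{-1}\|T\|\omega(b)$ for all $a,b\in M_+$. Thus $f$ is a
binormal state at infinity, and $f(T)=0$. Taking $a=b=0$ gives a contradiction.

Let $c$ be the sum, over all $T$ in the subset, of the elements $a+b$ so obtained. Let $p$ be the
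spectral projection of $c$ for $[0,\eps/3]$. Then $\omega(1-p)\le3\omega(c)/\eps$, which is less than $\eta$ if
$\delta$ is small. Compressing \eqref{eq:dom} by $pp'$ gives $pp'Tpp'\le\eps$ in $\Qc$, and the same holds for $-T$.
\end{proof}

The next lemma is a familiar use of quasicentral approximate units. Recall that the convex hull of any
approximate unit of an ideal contains a quasicentral one \cite[Theorem 1]{Ar}.

\begin{lem}\label{lem:cutoff}
Let $F\subseteq M$ be finite and let $p_n\in M$ be projections tending strongly to $1$. After
passing to a subsequence, there are positive contractions $h_n\in M$ tending strongly to $1$ such that
\[
\|h_n(1-p_n)\|\to0,\qquad\|[h_n,x]\|\to0\quad(x\in F).
\]
If $p_n\ne1$ for all $n$, we may arrange that every $h_n$ has nonzero kernel.
\end{lem}
\begin{proof}
Let $\Ic$ be the C$^*$--algebra of bounded sequences in $M$ that tend $*$--strongly to $0$.
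Identifying $M$ with the constant sequences, $\Ic$ is an ideal of $\Ic+M$, and it contains $(1-p_n)_n$.
So for each $l$ there is a positive contraction $(u^l_n)_n\in\Ic$ with
$\|(1-u_n^l)(1-p_n)\|<1/l$ and $\|[u^l_n,x]\|<1/l$ for all $n$ and all $x\in F$. Choose
$n(1)<n(2)<\cdots$ with $\omega(u^l_{n(l)})<1/l$, and put $h_l=1-u^l_{n(l)}$.
If $p_{n(l)}\neq1$, then the spectrum of $h_l$ meets $[0,1/l)$, and we replace $h_l$ by $(h_l-1/l)_+$.
\end{proof}

\begin{prop}\label{prop:local}
Let $M$ be biexact, let $F\subseteq M$ be a finite set of contractions and let $\eps,\eta>0$. Then there
are a projection $p\in M$ with $\omega(1-p)<\eta$, u.c.p.\ maps $\phi:M\to M_k$ and $\psi:M_k\to B(H)$, and
a completely positive contraction $\nu:M\otimes M'\to B(H)$, such that for all $a,b\in F$,
\[
\|p(\psi\phi(a)-a)p\|\le\eps,\qquad
\|pp'(\nu(a\otimes b')-ab')pp'\|_\ess\le\eps .
\]
\end{prop}
\begin{proof}
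Assume $\eps\le1$ and put $\delta=\eps^2/100$. By \eqref{eq:B1} and rescaling, we can choose $\phi$ and $\psi$
from the nets so that
\[
\psi\phi(a)-a=c_a^*Z_ad_a\qquad(a\in F),
\]
where $\|Z_a\|\le1$, $c_a,d_a\in M$, and $c=\sum_{a\in F}(c_a^*c_a+d_a^*d_a)$ satisfies $\omega(c)<\delta\eta/2$.
These maps are now fixed.

Let $e_{ij}$ be the matrix units of $M_k$. By \eqref{eq:B2} and Lemma~\ref{lem:egorov}, there are
projections $r_n\in M$ tending strongly to $1$ with $\|r_nr_n'[\psi(e_{ij}),b']r_nr_n'\|_\ess\to0$ for $b\in F$.
Apply Lemma~\ref{lem:cutoff} to $F$ and $(r_n)$, and put $g_n=h_nh_n'$. Then $\|[g_n,b']\|\to0$ and
$\|g_n(1-r_nr_n')\|\to0$, so
\[
\|[g_n\psi(e_{ij})g_n,b']\|_\ess\to0\qquad(b\in F).
\]
The matrix $(g_n\psi(e_{ij})g_n)_{i,j}$ is positive and has norm at most $k$. Let $(s^n_{ij})_{i,j}$ be its square
root. Polynomial approximation shows that $\|[s^n_{ij},b']\|_\ess\to0$ for $b\in F$. Define
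$\mu_n:M_k\otimes M'\to B(H)$ by
\[
\mu_n(e_{ij}\otimes x)=\sum_{l=1}^k(s^n_{li})^*\,x\,s^n_{lj}.
\]
This map is completely positive, $\mu_n(1)=g_n^2\le1$, and
$\|\mu_n(m\otimes b')-g_n\psi(m)b'g_n\|_\ess\to0$ for $m\in M_k$ and $b\in F$. Hence, for $n$ large, the
map $\nu=\mu_n\circ(\phi\otimes\id)$ and the elements $h=h_n$ and $g=g_n$ satisfy
\[
\omega(1-h)<\delta\eta/2,\qquad\|\nu(a\otimes b')-g\,\psi\phi(a)b'\,g\|_\ess\le\delta\quad(a,b\in F).
\]

Let $p$ be the spectral projection of $c+1-h$ for $[0,\delta]$, so that $\omega(1-p)<\eta$. Each of
$c_ap$, $d_ap$ and $(1-h)p$ has norm at most $\delta^{1/2}$. Therefore $\|p(\psi\phi(a)-a)p\|\le\delta$ and
$\|(1-g)pp'\|\le2\delta^{1/2}$. Since $p$ commutes with $b'$ and $p'$, we also have
$\|pp'(\psi\phi(a)-a)b'pp'\|\le\delta$. Altogether,
\[
\|pp'(\nu(a\otimes b')-ab')pp'\|_\ess\le2\delta+4\delta^{1/2}\le\eps.\qedhere
\]
\end{proof}

\section{Inserting a Finite Dimensional Corner}

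In this section we prove the inductive step, Proposition~\ref{prop:step}. The estimates have to
be uniform over matrix coefficients of all sizes, and they have to survive later cutoffs, which
rescale the generators. The following notation takes care of both requirements.

A \emph{tuple} will always mean a tuple $y=(y_1,\ldots,y_m)$ of self--adjoint contractions in a unital
C$^*$--algebra. If $w$ is a word in $m$ letters, then $|w|$ is its length and $w(y)$ is the
corresponding product. The empty word gives $1$. A \emph{polynomial} $P$ and a \emph{double
polynomial} $R$ \emph{of type} $(m,d)$ are formal sums
\[
P=\sum_{|w|\le d}a_w\otimes w,\qquad R=\sum_{|v|,|w|\le d}a_{v,w}\otimes v\otimes w,
\]
with coefficients in a matrix algebra $M_r$ of arbitrary size. We put $|P|=\sum\|a_w\|$,
$|R|=\sum\|a_{v,w}\|$ and $P(y)=\sum a_w\otimes w(y)$. For tuples $y,z$ in $M$ we put
\begin{align*}
R(y,z)&=\sum a_{v,w}\otimes v(y)w(z)'\in M_r\otimes B(H),\\
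R^\otimes(y,z)&=\sum a_{v,w}\otimes v(y)\otimes w(z)'\in M_r\otimes M\otimes M'.
\end{align*}
Matrix amplifications of operators and maps will not be indicated. With $s$ and $t$ ranging over
$[0,1]$, and $Q$ a finite rank projection on $H$, define
\begin{gather*}
\|P\|_y=\max_t\|P(ty)\|,\qquad\|R\|^\otimes_y=\max_{s,t}\|R^\otimes(sy,ty)\|,\\
\|R\|^Q_y=\max_{s,t}\|Q^\perp R(sy,ty)Q^\perp\|.
\end{gather*}
None of these quantities, nor $|P|$ or $|R|$, increases when the variables of $P$ or $R$ are scaled by
numbers in $[0,1]$. So in order to bound one of the three maxima in terms of such quantities, for all
$P$ or $R$ of a given type, it is enough to consider $s=t=1$.

When the type is understood, we write $z\prec_\eps y$ if $\|P\|_z\le\|P\|_y+\eps|P|$ for all $P$ of that type.
This inequality extends to operator coefficients, by compressing to finite dimensional subspaces. For
tuples in $M$ it passes to $z'$ and $y'$, by conjugating the coefficients. Applying it in one tensor
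factor at a time gives
\begin{equation}\label{eq:tensor}
z\prec_\eps y\quad\Longrightarrow\quad\|R\|^\otimes_z\le\|R\|^\otimes_y+2\eps|R|.
\end{equation}
We will also use the inequality
\begin{equation}\label{eq:pinch}
\Big\|\sum_\alpha G_\alpha X_\alpha G_\alpha\Big\|\le\max_\alpha\|X_\alpha\|,
\end{equation}
which holds whenever the $G_\alpha$ are self--adjoint and $\sum G_\alpha^2=1$.

Given an integer $L\geq1$, let $t_i=i/L$ for $0\le i\le L$. Fix continuous functions
$\gamma_i:[0,1]\to[0,1]$ such that $\sum\gamma_i^2=1$ and $\gamma_i(t)=0$ when $|t-t_i|\ge1/L$. Note that
$\gamma_i(0)=0$ for $i\ge1$.

\begin{lem}\label{lem:cone}
Let $y$ be a tuple and let $h_n$ be positive contractions with $\|[h_n,y_j]\|\to0$ for all $j$. Put
$y^n=h_n^{1/2}yh_n^{1/2}$. Then for every word $w$,
\[
\limsup_n\Big\|w(y^n)-\sum_{i=0}^L\gamma_i(h_n)\,w(t_iy)\,\gamma_i(h_n)\Big\|\le|w|/L .
\]
Consequently, for every type and every $\eps>0$, we have $y^n\prec_\eps y$ for large $n$.
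\end{lem}
\begin{proof}
Up to an error tending to $0$ in norm, the difference equals
$\sum_i\gamma_i(h_n)^2(h_n^{|w|}-t_i^{|w|})w(y)$. On the support of $\gamma_i$ we have
$|t^{|w|}-t_i^{|w|}|\le|w|/L$, which gives the estimate. For the last assertion, take $L>d/\eps$ and use~\eqref{eq:pinch}.
\end{proof}

The next lemma supplies the matrices for the corner. Its proof follows Voiculescu~\cite{Vo91}.

\begin{lem}\label{lem:matrices}
Let $y$ be an $m$--tuple in $M$, let $\phi:M\to M_k$ be u.c.p., and fix $d$ and $\eps>0$. There is an
$m$--tuple $\rho$ in some $M_\ell$ such that $\rho\prec_\eps y$ and, for all $P$ of type $(m,d)$,
\[
\max\big(\|P\|_\rho,\ \max_t\|\phi(P(ty))\|\big)\le\|P(\rho)\|+\eps|P|.
\]
\end{lem}
\begin{proof}
Let $\phi=W^*\pi(\cdot)W$ be a Stinespring dilation. Choose finite rank positive contractions $\kappa_n$ with
$\|[\kappa_n,\pi(y_j)]\|\to0$ and $\|\kappa_nW-W\|\to0$. Put $\zeta^n=\kappa_n^{1/2}\pi(y)\kappa_n^{1/2}$. Then
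$W^*w(\zeta^n)W\to\phi(w(y))$ for every word $w$. By Lemma~\ref{lem:cone}, $\zeta^n\prec_\eps y$ for large $n$.
Fix a large $n$, and let $\zeta$ be the restriction of $\zeta^n$ to the finite dimensional reducing subspace
$\ran\kappa_n+\ran W$. Then $\zeta\prec_\eps y$ and
\[
\max_t\|\phi(P(ty))\|\le\|P\|_\zeta+\tfrac\eps2|P|.
\]
Take $L\ge2d/\eps$ and $\rho=\bigoplus_{i=0}^Lt_i\zeta$. We have
$\|P\|_\rho=\|P\|_\zeta\le\|P(\rho)\|+\frac\eps2|P|$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:step}
Let $M$ be a biexact factor, not of type {\rm I}, with separable predual. Let $y$ be an $m$--tuple in $M$, let
$\Fc$ be a finite set of finite rank projections on $H$, and fix $d$ and $\eps>0$. Then there are an $m$--tuple $z$
in $M$, an $m$--tuple $\rho$ in some $M_\ell$, an isometry $V:\Cpx^\ell\to H$ and a finite rank projection $Q$ such
that the following hold for all $j$, all $E\in\Fc$, and all $P$ and $R$ of type $(m,d)$:
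\begin{enumerate}
\item[(a)] $\|(z_j-y_j)E\|\le\eps$;
\item[(b)] $z_jV=V\rho_j$;
\item[(c)] $z\prec_\eps y$ and $\|P\|_z\le\|P(\rho)\|+\eps|P|$;
\item[(d)] $\|R\|^E_z\le\max(\|R\|^E_y,\|R\|^\otimes_y)+\eps|R|$;
\item[(e)] $\|R\|^Q_z\le\|R\|^\otimes_y+\eps|R|$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\delta=\eps/4$ and fix $L>d/\delta$. In this proof, $v$ and $w$ are words of length at most $d$. We will
construct a sequence of candidates $z^n$, and show that $z=z^n$ works for large $n$.

Apply Proposition~\ref{prop:local} to the set of all $w(y)$, with both tolerances equal to $1/n$. We get
$p_n$, $\phi_n$, $\psi_n$ and $\nu_n$, with $p_n\to1$ strongly. The estimates there persist when $p_n$ is made
smaller, and $M$ has no minimal projections, so we may assume $p_n\ne1$. After passing to a subsequence,
Lemma~\ref{lem:cutoff} gives positive contractions $h_n\to1$ that asymptotically commute with $y$ and satisfy
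$\|h_n(1-p_n)\|\to0$. The projection $e_n$ onto $\ker h_n$ is nonzero, and $e_n\le1-h_n$ tends strongly to $0$.

Let $\rho^n$ be the tuple in $M_{\ell(n)}$ given by Lemma~\ref{lem:matrices} for $\phi_n$, $d$ and $\delta$. The factor
$e_nMe_n$ is not of type I, so it contains a copy $D_n$ of $M_{\ell(n)}$ with unit $e_n$. We regard $\rho^n$ as a tuple
in $D_n$ and define
\[
y^n=h_n^{1/2}yh_n^{1/2},\qquad z^n=y^n+\rho^n .
\]
The two summands are supported under $1-e_n$ and $e_n$, respectively. So $z^n$ is a tuple, and
\begin{equation}\label{eq:max}
\|P\|_{z^n}\le\max(\|P\|_{y^n},\|P\|_{\rho^n}).
\end{equation}

Since $z^n\to y$ strongly, (a) holds for large $n$. For (b), let $u_{ab}$ be the matrix units of $D_n$, take a unit
vector $\xi\in u_{11}H$, and let $V$ send the $a$th basis vector to $u_{a1}\xi$.

We turn to (c). Lemmas~\ref{lem:cone} and~\ref{lem:matrices}, with \eqref{eq:max}, show that
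\begin{equation}\label{eq:zy}
z^n\prec_\delta y
\end{equation}
for large $n$. Write $g_i=\gamma_i(h_n)$, suppressing the index $n$. If $i\ge1$, then $\gamma_i(0)=0$, so
$\|g_i(1-p_n)\|\to0$. It follows that
\[
\big\|g_i\big(w(t_iy)-\psi_n\phi_n(w(t_iy))\big)g_i\big\|\to0 .
\]
For $i=0$ the expression vanishes, because $w(t_0y)$ is a scalar. By Lemma~\ref{lem:cone}, for large $n$,
\[
\Big\|w(y^n)-\sum_ig_i\,\psi_n\phi_n(w(t_iy))\,g_i\Big\|\le\delta .
\]
Now \eqref{eq:pinch} and the choice of $\rho^n$ give
\[
\|P\|_{y^n}\le\max_t\|\phi_n(P(ty))\|+\delta|P|\le\|P(\rho^n)\|+2\delta|P|.
\]
We also have $\|P\|_{\rho^n}\le\|P(\rho^n)\|+\delta|P|$, so (c) follows from \eqref{eq:max}.

Next we prove versions of (d) and (e) for $y^n$. Put $G_{ij}=g_ig_j'$, so that $\sum G_{ij}^2=1$. Multiplying the
approximations of Lemma~\ref{lem:cone} for $v(y^n)$ and $w(y^n)'$, we get for large $n$
\begin{equation}\label{eq:double}
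\Big\|v(y^n)w(y^n)'-\sum_{i,j}G_{ij}\,v(t_iy)w(t_jy)'\,G_{ij}\Big\|\le2\delta .
\end{equation}
Each $G_{ij}$ converges strongly to a scalar, so $\|[G_{ij},E]\|\to0$ for $E\in\Fc$. We may therefore compress
\eqref{eq:double} by $E^\perp$ and move $E^\perp$ past the $G_{ij}$, at a further cost of $\delta$. By \eqref{eq:pinch},
\begin{equation}\label{eq:old}
\|R\|^E_{y^n}\le\|R\|^E_y+3\delta|R|
\end{equation}
for large $n$. The projection $f_n=(1-e_n)(1-e_n')$ tends strongly to $1$, so for large $n$ we also have
\begin{equation}\label{eq:fE}
\|[f_n,E]\|\le\delta/4\qquad(E\in\Fc).
\end{equation}

To find $Q$, define
\[
X_{ij}(v,w)=\begin{cases}
\nu_n\big(v(t_iy)\otimes w(t_jy)'\big)&\text{if }i,j\ge1,\\
v(t_iy)w(t_jy)'&\text{if $i=0$ or $j=0$.}
\end{cases}
\]
In both cases
\begin{equation}\label{eq:X}
\Big\|\sum_{v,w}a_{v,w}\otimes X_{ij}(v,w)\Big\|\le\|R\|^\otimes_y .
\end{equation}
Indeed, in the first case $\nu_n$ is completely contractive, and in the second one of the two factors is a
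scalar. For $i,j\ge1$ we have $\|G_{ij}(1-p_np_n')\|\to0$. So the choice of $\nu_n$ and \eqref{eq:double} give, for large $n$,
\[
\Big\|v(y^n)w(y^n)'-\sum_{i,j}G_{ij}X_{ij}(v,w)G_{ij}\Big\|_\ess<3\delta .
\]
Now fix $n$ so large that all of the above holds. There are finitely many pairs $(v,w)$. Hence there is a
finite rank projection $Q$ such that all these differences have norm at most $3\delta$ after compression by
$Q^\perp$. Enlarging $Q$, we may assume that it commutes with $f=f_n$. From \eqref{eq:pinch} and \eqref{eq:X} we obtain
\begin{equation}\label{eq:new}
\|R\|^Q_{y^n}\le\|R\|^\otimes_y+3\delta|R|.
\end{equation}

It remains to account for the corner. Fix $s,t\in[0,1]$, and put $Z=R(sz^n,tz^n)$ and $Y=R(sy^n,ty^n)$. Both commute with
$e_n$ and $e_n'$, and $Zf=Yf$. The operator $Ze_n$ is the image of $R^\otimes(sz^n,tz^n)(e_n\otimes1)$ under the
multiplication map on $D_n\otimes M'$. This map is a $*$--homomorphism of C$^*$--algebras, since $D_n$ is finite
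dimensional. Thus $\|Ze_n\|\le\|R\|^\otimes_{z^n}$, and the same bound holds for $Ze_n'$. As $1-f=e_n+(1-e_n)e_n'$, it follows from
\eqref{eq:zy} and \eqref{eq:tensor} that
\[
\|Z(1-f)\|\le\|R\|^\otimes_y+2\delta|R|.
\]
We have $Z=fYf+(1-f)Z(1-f)$. Therefore, for every projection $S$ on $H$,
\[
\|S^\perp ZS^\perp\|\le\max\big(\|S^\perp YS^\perp\|,\ \|R\|^\otimes_y+2\delta|R|\big)+4\|[f,S]\|\,|R|.
\]
Taking $S=E$ and using \eqref{eq:old} and \eqref{eq:fE} gives (d). Taking $S=Q$ and using \eqref{eq:new} gives (e).
\end{proof}

\section{Construction of the Dense Subalgebras}

We now iterate Proposition~\ref{prop:step}, adding one generator at each stage. Part (a) makes the
generators converge and keeps them weakly dense. By (b) and (c), the $n$th corner nearly determines the
norm of the limit on polynomials of type $(n,n)$. Part (e) creates an estimate at infinity, and (d) preserves it
from then on.

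We will use the following well known perturbation lemma.

\begin{lem}\label{lem:ucp}
Let $X$ be a subspace of a unital C$^*$--algebra $B$, with $1\in X$. Let $\Lambda:X\to B(\Lc)$ be unital with
$\|\Lambda\|_\cb\le1+\eps$. Then there is a u.c.p.\ map $\Theta:B\to B(\Lc)$ with
$\|\Theta|_X-\Lambda\|\le\eps+(2\eps)^{1/2}$.
\end{lem}
\begin{proof}
By the factorization theorem for complete contractions \cite[Theorem B.7]{BO}, we can write
$(1+\eps)^{-1}\Lambda=W_1^*\pi(\cdot)W_2$, where $\pi$ is a unital representation of $B$ and $W_1,W_2$ are isometries. Then
$W_1^*W_2=(1+\eps)^{-1}$, so $\|W_1-W_2\|^2\le2\eps$. Take $\Theta=W_1^*\pi(\cdot)W_1$.
\end{proof}

\begin{thm}\label{thm:construction}
Let $M$ be a biexact factor, not of type {\rm I}, with separable predual. Then there are self--adjoint contractions
$y_1,y_2,\ldots$ in $M$ such that $A=C^*(1,y_1,y_2,\ldots)$ has the following properties:
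\begin{enumerate}
\item $A$ is weakly dense in $M$;
\item there is a point--norm continuous path $(\alpha_t)_{0\le t\le1}$ of unital $*$--endomorphisms of $A$ with
$\alpha_t(y_j)=ty_j$;
\item $A$ is exact and quasidiagonal;
\item the map $a\otimes b'\mapsto ab'+K(H)$ extends to a $*$--homomorphism $\sigma:A\otimes JAJ\to\Qc$ which has a
u.c.p.\ lift to $B(H)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take a countable, strongly dense set of self--adjoint contractions in $M$, and list it as $x_1,x_2,\ldots$ with each
element repeated infinitely often. Let $E_0$ be the projection onto $\Cpx\xi_0$, and put $y^{(1)}=(x_1)$. Given the $n$--tuple
$y^{(n)}$, apply Proposition~\ref{prop:step} to it with $d=n$, $\eps=2^{-n}$ and
\[
\Fc=\{E_0\}\cup\{V_lV_l^*:l<n\}\cup\{Q_l:l<n\}.
\]
Call the results $z^{(n)}$, $\rho^{(n)}$, $V_n$ and $Q_n$, and put $y^{(n+1)}=(z^{(n)},x_{n+1})$.

By (a), for each $j$ the sequence $(y^{(n)}_j\xi_0)_{n\ge j}$ is Cauchy. So $y_j^{(n)}$ converges strongly to a self--adjoint
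contraction $y_j\in M$, and $\|(y_j-x_j)\xi_0\|\le2^{1-j}$. Because of the repetitions, every $x_j$ is a strong limit
of a subsequence of $y_1,y_2,\ldots$. This proves (1).

Fix $d$, and let $P$ and $R$ be of type $(d,d)$. We evaluate them on the first $d$ entries of longer tuples, and
write $y=(y_1,\ldots,y_d)$. Let $n\ge d$ and put $\eta_n=(d+2)2^{-n}$. By (c), used at stage $n$ and at all later stages,
\[
\|P\|_{y^{(l)}}\le\|P(\rho^{(n)})\|+2^{1-n}|P|\qquad(l>n).
\]
The same bound holds for $\|P\|_y$, since the norm is lower semicontinuous in the strong topology. By (b) at stage
$n$ and (a) at later stages, $\|y_jV_n-V_n\rho^{(n)}_j\|\le2^{-n}$ for $j\le n$. Hence
\begin{equation}\label{eq:inter}
\|w(y)V_n-V_nw(\rho^{(n)})\|\le|w|\,2^{-n}
\end{equation}
for every word $w$ in $d$ letters. Combining these estimates, we get
\begin{equation}\label{eq:norming}
\max\big(\|P\|_y,\|P\|_{y^{(l)}}\big)\le\|V_n^*P(y)V_n\|+\eta_n|P|\qquad(l>n).
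\end{equation}
Letting $n\to\infty$ gives $\|P(ty)\|\le\|P(y)\|$ for all $t\in[0,1]$. Since $d$ is arbitrary, the endomorphisms
$\alpha_t$ exist. The path is continuous on polynomials, and therefore on $A$. This proves (2).

Let $X_d\subseteq A$ be the span of the words $w(y)$ of length at most $d$. These spaces increase and have dense union. Choose
a basis of $X_d$ consisting of words. Its coordinate functionals are completely bounded. So there is a constant $C_d$,
independent of $r$, such that every $u\in M_r\otimes X_d$ equals $P(y)$ for some $P$ with $|P|\le C_d\|u\|$. By \eqref{eq:norming},
\[
(1-C_d\eta_n)\|u\|\le\|V_n^*uV_n\|.
\]
Thus, for large $n$, compression by $V_n$ is injective on $X_d$, and its inverse is a unital map whose completely bounded
norm tends to $1$. Lemma~\ref{lem:ucp} gives u.c.p.\ maps $\Psi_n$ from matrix algebras into $B(H)$ such that
$\Psi_n(V_n^*aV_n)\to a$ in norm for $a\in X_d$. Hence the inclusion $A\subseteq B(H)$ is nuclear, and $A$ is exact. The u.c.p.\ maps
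$a\mapsto V_n^*aV_n$ are asymptotically isometric, and by \eqref{eq:inter} they are asymptotically multiplicative. So $A$ is
quasidiagonal~\cite{Vo91}. This proves (3).

By \eqref{eq:norming}, $y^{(l)}\prec_{\eta_n}y$ for type $(d,d)$ and all $l>n$. By (2), we have
$\|R\|_y^\otimes=\|R^\otimes(y,y)\|$. So \eqref{eq:tensor} gives
\[
\|R\|^\otimes_{y^{(l)}}\le\beta:=\|R^\otimes(y,y)\|+2\eta_n|R|\qquad(l>n).
\]
Put $Q=Q_{n+1}$. Using (e) at stage $n+1$, and then (d) with $E=Q$ at each later stage, we find by induction that
\[
\|R\|^Q_{y^{(l+1)}}\le\beta+(2^{-n-1}+\cdots+2^{-l})|R|\qquad(l>n).
\]
Passing to the strong limit yields
\begin{equation}\label{eq:lift}
\|Q_{n+1}^\perp R(y,y)Q_{n+1}^\perp\|\le\|R^\otimes(y,y)\|+3\eta_n|R|.
\end{equation}

Let $\mu$ be the multiplication map on the algebraic tensor product of $A$ and $JAJ$. Arguing with a basis as before, we see from
\eqref{eq:lift} that the unital maps
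\[
X_d\otimes JX_dJ\to B(Q_{n+1}^\perp H),\qquad u\mapsto Q_{n+1}^\perp\mu(u)Q_{n+1}^\perp,
\]
have completely bounded norms tending to $1$. Apply Lemma~\ref{lem:ucp} with $B=A\otimes JAJ$, and add to each resulting map a
state multiplied by $Q_{n+1}$. We obtain u.c.p.\ maps $\Theta_n:A\otimes JAJ\to B(H)$ with
$\|\Theta_n(u)-\mu(u)\|_\ess\to0$ for $u\in X_d\otimes JX_dJ$. In particular, $\|\mu(u)\|_\ess\le\|u\|$. Since $d$ is arbitrary,
$\sigma$ exists and is a point--norm limit of maps having u.c.p.\ lifts. By Arveson's theorem \cite[Theorem 6]{Ar}, the
liftable u.c.p.\ maps from a separable C$^*$--algebra into a quotient form a point--norm closed set. This proves (4).
\end{proof}

We now have Properties (I) and (II) for biexact factors that are not of type I.

\section{Trivial Extensions and Nuclear Algebras}

In this section we find the nuclear algebra required in Property (III). The idea is that the homotopy $(\alpha_t)$
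makes $\sigma$ equivalent to any faithful representation of $A\otimes JAJ$ of infinite multiplicity. We can therefore choose a
representation in which there is room for a nuclear algebra containing $A$.

The following lemma is a standard consequence of theorems of Kasparov and Voiculescu.

\begin{lem}\label{lem:ext}
Let $B$ be a separable unital C$^*$--algebra whose identity map is homotopic, through unital $*$--endomorphisms, to one with range
$\Cpx1$. Let $H$ be separable and infinite dimensional. Suppose $\sigma:B\to\Qc$ is a unital $*$--monomorphism with a u.c.p.\ lift, and
$\lambda:B\to B(H)$ is a unital representation such that $\dot\lambda$ is injective. Then $\sigma=u\dot\lambda(\cdot)u^*$ for some unitary $u\in\Qc$.
\end{lem}
\begin{proof}
Since it has a u.c.p.\ lift, $\sigma$ defines an invertible element of $\operatorname{Ext}(B)$. The group of invertible elements is
isomorphic to $KK^1(B,\Cpx)$, which is homotopy invariant (\cite{Ka}; see also \cite[\S\S15, 17]{Bl}). Here it equals
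$KK^1(\Cpx,\Cpx)=0$. So there are representations $\lambda_1$ and $\lambda_2$ of $B$ on separable spaces, possibly degenerate, such that
$\sigma\oplus\dot\lambda_1$ is unitarily equivalent to $\dot\lambda_2$. After cutting down by the images of $1$, we may assume that
$\lambda_1$ and $\lambda_2$ are unital. The equivalence is then implemented by an operator that is unitary modulo the compacts.

Voiculescu's theorem~\cite{Vo76} says that a unital $*$--monomorphism from $B$ to $\Qc$ is unchanged, up to unitary equivalence, when a
unital representation on a separable space is added to it. Thus $\sigma$ is equivalent to $\dot\lambda_2$. In particular $\dot\lambda_2$ is
injective, and so $\dot\lambda_2$, $\dot\lambda_2\oplus\dot\lambda$ and $\dot\lambda$ are all equivalent.
\end{proof}

\begin{thm}\label{thm:nuclear}
Let $M$ and $A$ be as in Theorem~\ref{thm:construction}. Then there is a separable, unital, nuclear C$^*$--algebra
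$\Cc\subseteq B(H)$, containing $A$ and $K(H)$, such that $[\Cc,JAJ]\subseteq K(H)$. Moreover, $\Cc/K(H)$ is isomorphic to the Cuntz algebra $\Oc_2$.
\end{thm}
\begin{proof}
We first check that $\sigma$ is injective. A nonzero closed ideal in a spatial tensor product contains a nonzero elementary tensor
\cite[Lemma 4.1.9]{Ro}. So if $\ker\sigma\ne0$, there are nonzero $a,b\in A_+$ such that $ab'$ is compact. Take nonzero spectral
projections $p$ of $a$ and $q$ of $b$, for intervals bounded away from $0$. Then $pq'$ has finite rank, and it is nonzero because $M$ is a
factor. The factor $pMp$ has a nonzero normal representation on $pq'H$, so it is finite dimensional. This contradicts the assumption that
$M$ is not of type I.

Every separable, unital, exact C$^*$--algebra embeds unitally in $\Oc_2$ \cite[Theorem 2.8]{KP}. So we may regard
$B=A\otimes JAJ$ as a unital subalgebra of $\Oc_2\otimes JAJ$. Let $\lambda$ be a faithful unital representation of $\Oc_2\otimes JAJ$ on $H$, of
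infinite multiplicity. The endomorphisms $\alpha_t\otimes J\alpha_t(J\cdot J)J$ of $B$ give the homotopy required in Lemma~\ref{lem:ext}. Hence there is
a unitary $u\in\Qc$ such that $\sigma(x)=u\dot\lambda(x)u^*$ for all $x\in B$.

Let $\Cc$ be the preimage in $B(H)$ of $u\dot\lambda(\Oc_2\otimes1)u^*$. It is an extension of $\Oc_2$ by $K(H)$, so it is separable and nuclear. For
$a\in A$, the image of $a$ in $\Qc$ is $u\dot\lambda(a\otimes1)u^*$, so $a\in\Cc$. The image of $a'$ is $u\dot\lambda(1\otimes a')u^*$, which commutes
with the image of $\Cc$.
\end{proof}

\section{The Akemann--Ostrand Conditions}

To finish the proof of Theorem~\ref{thm:main} we must deal with the center of $M$. The next lemma is a special case of the solidity
of biexact algebras~\cite{DP}. We include the short argument, which follows Ozawa~\cite{Oz04}.

\begin{lem}\label{lem:center}
Let $M$ be biexact, and let $z$ be a nonzero central projection such that the center of $Mz$ is diffuse. Then $Mz$ is semidiscrete.
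\end{lem}
\begin{proof}
Choose unitaries $u_n$ in the center of $Mz$ that tend weakly to $0$. For $T\in B(H)$, let $\Phi(T)$ be the weak limit of $u_nTu_n^*$ along a
fixed free ultrafilter. The map $\Phi$ is completely positive, sends $1$ to $z$, vanishes on $K(H)$, and is a bimodule map over both $M$ and $M'$.
So for each unit vector $\xi\in zH$, the state $\langle\Phi(\cdot)\xi,\xi\rangle$ is a binormal state at infinity. Hence $\Phi(\Nc)=0$. By
\eqref{eq:B2}, the range of $\Phi\psi_i$ commutes with $M'$, and therefore lies in $Mz$. By \eqref{eq:B1} and \eqref{eq:CS},
$\Phi\psi_i\phi_i(x)\to x$ weakly for $x\in Mz$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As explained in the introduction, it remains to prove that (1) implies (4).

Conditions \eqref{eq:B1} and \eqref{eq:B2} pass to any direct summand $Mz$, in its standard form on $zH$. To see this, fix a state $\chi$ on
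$Mz$ and use the maps $x\mapsto\phi_i(x+\chi(x)(1-z))$ and $m\mapsto z\psi_i(m)z$. Together with Lemma~\ref{lem:center}, this shows that $M$ is a finite or
countable direct sum of algebras $N_k$, each of which is either semidiscrete or a factor to which Theorem~\ref{thm:construction} applies.

For a summand of the second kind, Theorems~\ref{thm:construction} and~\ref{thm:nuclear} provide $A_k$, $\theta_k$ and $\Cc_k$ satisfying
(I)--(III). A semidiscrete von Neumann algebra with separable predual is hyperfinite (\cite{Co}; see \cite[Chapter XVI]{Ta}). For a summand of this kind we take
$A_k=\Cc_k$ to be a weakly dense unital AF subalgebra, and $\theta_k$ to be the multiplication map.

Using $c_0$--direct sums, put
\[
A=\Cpx1+\bigoplus_kA_k,\qquad\Cc=\Cpx1+\bigoplus_k\Cc_k .
\]
Then $A$ is exact and weakly dense, $\Cc$ is nuclear, and $[\Cc,JAJ]$ is contained in the $c_0$--sum of the algebras of compact operators
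of the summands. This gives (I) and (III). For $a=(a_k)$ and $b=(b_k)$ in $A$, the formula
$\theta(a\otimes b')=(\theta_k(a_k\otimes b_k'))_k$ defines a u.c.p.\ map on $A\otimes JAJ$. Each operator
$\theta_k(a_k\otimes b_k')-a_kb_k'$ is compact. If there are infinitely many summands, these operators tend to $0$ in norm, because $a_k$ and $b_k$
converge to scalars. This gives (II).
\end{proof}

Ding and Peterson~\cite{DP} showed that biexactness is preserved by taking subalgebras with faithful normal conditional expectation, by amplifications, and by free products
with respect to faithful normal states. Theorem~\ref{thm:main} transfers these results.

\begin{cor}\label{cor:perm}
Among von Neumann algebras with separable predual, condition {\rm(AO)}$^+$ and the strong condition {\rm(AO)} are preserved by taking subalgebras
with expectation, by amplifications, and by free products with respect to arbitrary faithful normal states.
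\end{cor}

\begin{cor}\label{cor:groups}
If $\Gamma$ is a countable biexact group, for instance a free group or a hyperbolic group, then every von Neumann subalgebra of $L(\Gamma)$ satisfies
{\rm(AO)}, {\rm(AO)}$^+$ and the strong condition {\rm(AO)} in its own standard form.
\end{cor}

We close with three remarks. First, the theorems of Houdayer and Isono~\cite{HI} are stated for the class obtained by closing the strong (AO)
algebras with separable predual under subalgebras with expectation. By Corollary~\ref{cor:perm}, this closure adds nothing, and the class
consists precisely of the biexact algebras with separable predual.

Second, even for $M=L(\Fb_2)$, our algebra $A$ is very different from the one considered by Akemann and Ostrand. Like the Popa algebras
of~\cite{BD}, it is quasidiagonal, and so it contains no copy of $C^*_r(\Fb_2)$. Unlike them it is not simple, since $\alpha_0$ is a character.

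Finally, Theorem~\ref{thm:main} shows that biexactness implies Ozawa's original condition (AO), but it makes no claim about the reverse implication.
The lifting in (II) comes from the uniformity of \eqref{eq:lift} over all matrix sizes, and that uniformity comes from the completely positive maps $\nu$
in Proposition~\ref{prop:local}.

\begin{thebibliography}{99}

\bibitem{AO} C.A.~Akemann, P.A.~Ostrand,
\emph{On a tensor product C$^*$--algebra associated with the free group on two generators},
J. Math. Soc. Japan \textbf{27} (1975), 589--599.

\bibitem{Ar} W.~Arveson, \emph{Notes on extensions of C$^*$--algebras},
Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{Bl} B.~Blackadar, \emph{K--theory for operator algebras}, second edition,
Cambridge University Press, 1998.

\bibitem{Br} N.P.~Brown, \emph{Invariant means and finite representation theory of C$^*$--algebras},
Mem. Amer. Math. Soc. \textbf{184} (2006), no.~865.

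\bibitem{BD} N.P.~Brown, K.J.~Dykema, \emph{Popa algebras in free group factors},
J. Reine Angew. Math. \textbf{573} (2004), 157--180.

\bibitem{BO} N.P.~Brown, N.~Ozawa, \emph{C$^*$--algebras and finite-dimensional approximations},
Graduate Studies in Mathematics, vol.~88, Amer. Math. Soc., 2008.

\bibitem{Co} A.~Connes, \emph{Classification of injective factors},
Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{Da} M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras},
Amer. J. Math. \textbf{122} (2000), 581--597.

\bibitem{DKP} C.~Ding, S.~Kunnawalkam Elayavalli, J.~Peterson,
\emph{Properly proximal von Neumann algebras}, Duke Math. J. \textbf{172} (2023), 2821--2894.

\bibitem{DP} C.~Ding, J.~Peterson, \emph{Biexact von Neumann algebras}, arXiv:2309.10161.

\bibitem{HI} C.~Houdayer, Y.~Isono,
\emph{Unique prime factorization and bicentralizer problem for a class of type III factors},
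Adv. Math. \textbf{305} (2017), 402--455.

\bibitem{Is} Y.~Isono, \emph{Examples of factors which have no Cartan subalgebras},
Trans. Amer. Math. Soc. \textbf{367} (2015), 7917--7937.

\bibitem{Ka} G.G.~Kasparov, \emph{The operator K--functor and extensions of C$^*$--algebras},
Math. USSR Izv. \textbf{16} (1981), 513--572.

\bibitem{KP} E.~Kirchberg, N.C.~Phillips,
\emph{Embedding of exact C$^*$--algebras in the Cuntz algebra $\Oc_2$},
J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem{Ma} B.~Magajna, \emph{C$^*$--convex sets and completely bounded bimodule homomorphisms},
Proc. Roy. Soc. Edinburgh Sect. A \textbf{130} (2000), 375--387.

\bibitem{Oz04} N.~Ozawa, \emph{Solid von Neumann algebras},
Acta Math. \textbf{192} (2004), 111--117.

\bibitem{Oz07} N.~Ozawa, \emph{Weakly exact von Neumann algebras},
J. Math. Soc. Japan \textbf{59} (2007), 985--991.

\bibitem{Ro} M.~R{\o}rdam, \emph{Classification of nuclear, simple C$^*$--algebras},
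Encyclopaedia Math. Sci., vol.~126, Springer, 2002, pp.~1--145.

\bibitem{Ta} M.~Takesaki, \emph{Theory of operator algebras III}, Springer, 2003.

\bibitem{Vo76} D.~Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem},
Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\bibitem{Vo91} D.~Voiculescu, \emph{A note on quasi-diagonal C$^*$--algebras and homotopy},
Duke Math. J. \textbf{62} (1991), 267--271.

\end{thebibliography}

\end{document}
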